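\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bl}{{\boldsymbol\ell}}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sa}{\mathsf a}
\newcommand{\ssc}{\mathsf c}
\newcommand{\W}{\langle W|}
\newcommand{\V}{|V\rangle}
\newcommand{\Vo}{|V_0\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\title{From multi-species asymmetric simple exclusion processes\\ with open boundaries to the open stationary horizon}
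\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a multiline queue formula for the stationary measure of the multi-species asymmetric simple exclusion process with open boundaries. It allows any number of species, any asymmetry $q\in[0,1)$, and general entry and exit rates $\alpha,\beta$. Each species is added by a layer of two rows of priority queues, whose customers are reflected at the ends of the interval. Such formulas were known for two species, and for $q=0$, $\alpha=\beta=1$. We then prove that near the triple point, in both the fan and the shock region, the height functions of all species converge jointly to an explicit random field that does not depend on $q$. This field is an analogue of the stationary horizon on an interval. One of its sections is the stationary measure of the open KPZ fixed point proposed by Barraquand and Le Doussal.
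\end{abstract}

\section{Introduction and main results}

\subsection{Preface}
The asymmetric simple exclusion process with open boundaries (open ASEP) is one of the few nonequilibrium systems whose stationary measure can be written down. For one species this is done by the matrix product ansatz \cite{DEHP}. Near the triple point of the phase diagram, the stationary height function converges to the process that Barraquand and Le Doussal \cite{BLD} proposed as the stationary measure of the open KPZ fixed point. This was proved by Bryc, Wang and Weso\l owski \cite{BWW} in the fan region, by Bryc and Zatitskii \cite{BZ} in the totally asymmetric case, and by Wang and Yang \cite{WY} in the shock region. See \cite{HW,SY} for recent developments.

With several species, the picture is complete on a ring. Ferrari and Martin \cite{FM} constructed the stationary measure of the totally asymmetric process from multiline queues. Their construction was extended to ASEP in \cite{PEM,Martin} and led to formulas for Macdonald polynomials \cite{CdGW,CMW22}. On the line, the multi-species measure scales to the stationary horizon \cite{Busani,BSS}, which describes the jointly invariant measures of the KPZ fixed point. There are counterparts on the circle \cite{CGS} and on the half-line \cite{DZ}.

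Much less is known with open boundaries. Cantini, Garbali, de Gier and Wheeler \cite{CGdGW} expressed the multi-species stationary measure through Koornwinder polynomials and showed that its normalization factorizes. Explicit formulas exist for two species \cite{Arita,Uchiyama,CMW17}. For more species, finding an analogue of the Ferrari--Martin construction has been an open problem. The best result known to us is due to Mandelshtam and Scrimshaw \cite{MS}, who used crystals of type $C$ to treat the totally asymmetric process with $\alpha=\beta=1$. That point lies deep inside the maximal current phase.

We give the construction for general $q,\alpha,\beta$ (Theorem \ref{thm:exact} and Corollary \ref{cor:tasep}). We then use it to find the joint scaling limit of all height functions near the triple point (Theorem \ref{thm:limit}).

\subsection{Multi-species asymmetric simple exclusion process with open boundaries}
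Fix $n,r\ge1$, $q\in[0,1)$ and $\alpha,\beta>0$. A configuration is a word $\sigma\in\{-r,\dots,r\}^n$, and $|\sigma_i|$ is the \emph{class} of site $i$. The transitions are as follows.
\begin{itemize}
\item The entries $\sigma_i,\sigma_{i+1}$ are exchanged at rate $1$ if $\sigma_i>\sigma_{i+1}$, and at rate $q$ if $\sigma_i<\sigma_{i+1}$.
\item If $\sigma_1<0$, it changes sign at rate $\alpha$. If $\sigma_n>0$, it changes sign at rate $\beta$.
\end{itemize}
The number of sites of each class is conserved. For $\bl=(\ell_1,\dots,\ell_r)$ with $0\le\ell_1<\dots<\ell_r<n$, let $\Omega_\bl$ be the set of configurations with
\[
\#\{i:|\sigma_i|<j\}=\ell_j,\qquad j=1,\dots,r.
\]
The increasing configuration without negative entries can be reached from every element of $\Omega_\bl$. Hence $\Omega_\bl$ carries a unique stationary measure $\pi_\bl$. We regard measures as column vectors and write $\cM$ for the generator acting on them.

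Applying an odd nondecreasing map to all entries gives a process of the same kind. If there are no zeros, then $(\one\{\sigma_i>0\})_i$ is the usual open ASEP, with entry rate $\alpha$ on the left, exit rate $\beta$ on the right, and no reverse boundary jumps. We use the parameters $A,C$ defined by
\[
\alpha=\frac{1-q}{1+C},\qquad \beta=\frac{1-q}{1+A},
\]
and assume $A,C\ge0$ (see Remark \ref{rem:scope}). The fan region is $AC<1$, the shock region is $AC>1$, and the triple point is $A=C=1$. Throughout, $0^0=1$.

\subsection{Main results}\label{sec:main}
Put $\bl'=(\ell_2,\dots,\ell_r)$. By raising every nonzero class by one, we view $\Omega_{\bl'}$ as a set of words in $\{0,\pm2,\dots,\pm r\}$. For $r=1$ it contains only the zero word. We describe a random procedure that turns an input $\sigma\in\Omega_{\bl'}$ into an output $\sigma'\in\Omega_\bl$.

A \emph{layer} consists of an integer $y\ge0$ and $2n+y$ \emph{servers}, each with a sign and a \emph{rank} $G\in\{0,1,\dots\}$. We denote servers by their signs and place them on a line, together with the input sites, in the order
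\begin{equation}\label{eq:order}
\zeta_1,\ \sigma_1,\ \xi_1,\ \ \zeta_2,\ \sigma_2,\ \xi_2,\ \ \dots,\ \ \zeta_n,\ \sigma_n,\ \xi_n,\ \ \underbrace{+,\dots,+}_{y}.
\end{equation}
The $\zeta_i$ form the second row. The other servers form the first row.

Each row has a positive queue, which travels from right to left, and a negative queue, which travels from left to right. A queue holds customers sorted by decreasing class. A server acts on the queue of its own row and sign. If its rank is $G$, it \emph{selects} and removes the $(G+1)$-th customer. If there is no such customer, it is \emph{idle}. The rules are these.
\begin{enumerate}[(a)]
\item At a site with $\sigma_i\ne0$, a customer of class $|\sigma_i|$ joins the first-row queue with the sign of $\sigma_i$.
\item A customer selected in the first row joins the second-row queue of the same sign. An idle positive first-row server puts a new customer of class $1$ into the positive second-row queue.
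\item If $\zeta_i$ selects a customer of class $j$, the output is $\sigma'_i=\zeta_ij$. If it is idle, the output is $0$ when $\zeta_i=+$ and $-1$ when $\zeta_i=-$.
\item The positive first-row queue starts with all customers who reach the right end in the two negative queues. The negative second-row queue starts with all customers of class at least $2$ who reach the left end in the two positive queues. The other two queues start empty.
\end{enumerate}
Rule (d) is circular. A \emph{routing} is a choice of the number of customers of each class, in each queue and at each position, that satisfies (a)--(d).

The length of the positive second-row queue depends only on the layer. So do its length $Q$ at the left end and the number $N$ of zeros in the output. Define a probability measure on layers by
\begin{equation}\label{eq:layer}
\Q_\ell\ \propto\ C^{Q}\,v(y)\,\one\{N=\ell\}\prod_{\text{servers}}(1-q)q^{G},\qquad v(y)=\prod_{i=1}^y\frac{A+q^i}{1-q^i}.
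\end{equation}
We will see that the total weight is finite when $ACq^\ell<1$. For $\sigma\in\Omega_{\bl'}$ set
\begin{equation}\label{eq:K}
K_\bl(\sigma',\sigma)=\prod_{j=2}^r\bigl(1-q^{\ell_j-\ell_1}\bigr)\cdot
\E_{\Q_{\ell_1}}\bigl[\text{number of routings with input $\sigma$ and output $\sigma'$}\bigr].
\end{equation}

\begin{theorem}\label{thm:exact}
Assume $ACq^{\ell_1}<1$. Then $K_\bl$ is a Markov kernel from $\Omega_{\bl'}$ to $\Omega_\bl$, and $\cM K_\bl=K_\bl\cM$. Consequently
\[
\pi_\bl=K_{(\ell_1,\dots,\ell_r)}\,K_{(\ell_2,\dots,\ell_r)}\cdots K_{(\ell_r)}\,\delta_{(0,\dots,0)}.
\]
\end{theorem}

Averaging over the ranks turns \eqref{eq:K} into a sum of products of explicit nonnegative factors; see \eqref{eq:T}. For $q=0$ all ranks vanish, and the construction is finite and needs no condition on $AC$.

\begin{corollary}\label{cor:tasep}
Let $q=0$ and $\alpha,\beta\in(0,1]$, and let $\bl$ be arbitrary. For each $j=1,\dots,r$, independently, sample $(\xi,\zeta)\in\{+,-\}^{2n}$ with probability proportional to $C^QA^y$. Here $y$ is the smallest integer for which $N=\ell_j$, and the weight is zero if there is none. Each layer has exactly one routing for its input. Passing the zero word through the layers $r,r-1,\dots,1$ gives a sample from $\pi_\bl$.
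\end{corollary}

We turn to the scaling limit.

\begin{assumption}\label{ass}
The parameter $q\in[0,1)$ is fixed, and $A=A_n$, $C=C_n$ satisfy
\[
\sqrt n(1-A_n)\to\sa\in\mathbb R,\qquad \sqrt n(1-C_n)\to\ssc\in\mathbb R .
\]
\end{assumption}

Let $\sigma$ have the stationary law of the system in which each class $1,\dots,n$ occurs once. Every system of size $n$ is a projection of this one. Define
\[
h_n(\kappa,x)=\sum_{i\le nx}\bigl(2\cdot\one\{\sigma_i>\kappa\sqrt n\}-1\bigr),\qquad \kappa\in\mathbb R,\ x\in[0,1].
\]

The limit is built from pairs $B=(B_1,B_2)$ of continuous functions on $[0,1]$. Write $D=(B_1-B_2)/2$ and $D^*=\max D$. For $\kappa\ge0$, let $\mathbb P_\kappa$ be the law whose density with respect to two independent standard Brownian motions is proportional to
\begin{equation}\label{eq:Pk}
e^{-(\sa+\ssc)D^*+\sa D(1)}\,\one\{D^*-D(1)>\kappa\}.
\end{equation}
Define the pair $h_\kappa[B]=(h^+,h^-)$ by
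\begin{equation}\label{eq:hpm}
h^+(x)=B_2(x)-2\min\Bigl\{\kappa,\ D^*-\max_{[x,1]}D\Bigr\},\qquad h^-(x)=B_2(x).
\end{equation}
Given another pair $f=(f^+,f^-)$, put $\Delta=f^-(1)-f^+(1)$ and
\begin{align*}
\Phi^+(x)&=\max_{x\le z\le w\le1}\bigl[f^+(w)+B_1(z)-B_1(w)+B_2(x)-B_2(z)\bigr],\\
\Phi^-(x)&=\max_{0\le w\le z\le x}\bigl[f^-(w)+B_1(z)-B_1(w)+B_2(x)-B_2(z)\bigr],\\
t&=\max\{\Phi^+(0),\ \Phi^-(1)-\Delta-h^+(1)\},\qquad s=\max\{\Phi^-(1),\ t+h^-(1)\}-\Delta .
\end{align*}
The transformation $\cT_\kappa[B]$ maps $f$ to the pair
\begin{equation}\label{eq:cT}
\Bigl(\max\{\Phi^+,\ s+h^+-h^+(1)\}-t,\ \ \max\{\Phi^-,\ t+h^-\}-t\Bigr).
\end{equation}

\begin{theorem}\label{thm:limit}
Under Assumption \ref{ass}, $n^{-1/2}h_n$ converges in law, uniformly on compact subsets of $\mathbb R\times[0,1]$, to a continuous random field $\cH=\cH^{\sa,\ssc}$. Its law is determined as follows. Let $0<\kappa_1<\dots<\kappa_r$, and let $B^1,\dots,B^r$ be independent with laws $\mathbb P_{\kappa_1},\dots,\mathbb P_{\kappa_r}$. Then, jointly in $j=1,\dots,r$,
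\begin{equation}\label{eq:fdd}
\bigl(\cH(\kappa_j,\cdot),\,\cH(-\kappa_j,\cdot)\bigr)\ \overset d=\ \cT_{\kappa_1}[B^1]\circ\dots\circ\cT_{\kappa_{j-1}}[B^{j-1}]\,\bigl(h_{\kappa_j}[B^j]\bigr).
\end{equation}
The section $\cH(0,\cdot)$ has the law of $B_2$ under $\mathbb P_0$.
\end{theorem}

We call $\cH$ the \emph{open stationary horizon}. Under $\mathbb P_0$, the process $\eta=-\sqrt2D$ has density proportional to $\exp\bigl(((\sa+\ssc)\min\eta-\sa\,\eta(1))/\sqrt2\bigr)$ with respect to Brownian motion. Moreover $B_2=(\mathbb B+\eta)/\sqrt2$ for an independent Brownian motion $\mathbb B$. So $\cH(0,\cdot)$ is the process of \cite{BLD}. When there are no reverse boundary jumps, Theorem \ref{thm:limit} therefore contains the limit theorems of \cite{BWW,WY} for real $\sa,\ssc$. Our proof does not use those theorems or Askey--Wilson measures.

The proof of Theorem \ref{thm:exact} writes $K_\bl$ as a product of operators for joining and leaving a queue. In the bulk, the generators acting on the input and on the output produce the same rearrangements of this product, except at its two ends. The remaining terms are cancelled by two explicit boundary vectors, which encode rule (d).

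Several ingredients come from earlier work. Priority queues were used in \cite{FM}, and geometric skipping in \cite{PEM,Martin}. The queue operators are the $q$-oscillators of \cite{PEM,CdGW}. Proving an intertwining relation by telescoping follows \cite{DEHP,AAMP}. Using two rows for each class was suggested by the double-row transfer matrices of \cite{Sklyanin} and the factorization in \cite{CGdGW}. For $r=1$ a layer is a form of the two-species matrix ansatz \cite{Uchiyama}, close to the two-layer representations in \cite{DS,BCY,BZ}. The new ingredients are the interlaced order \eqref{eq:order} with queues travelling in both directions, the boundary rule (d), and the exact count of routings.

We end this part with two remarks.

\begin{remark}\label{rem:scope}
We do not treat reverse boundary jumps, that is, the rates usually called $\gamma$ and $\delta$. For $q>0$, Theorem \ref{thm:exact} covers every $\bl$ in the fan region. In the shock region it covers every $\bl$ with $\ell_1>\log(AC)/\log(1/q)$, which is enough for Theorem \ref{thm:limit}. The stationary probabilities are rational functions of $(A,C)$, so the theorem determines them for all $\alpha,\beta>0$ by continuation. We do not claim a positive formula outside the stated ranges.
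\end{remark}

\begin{remark}
Theorem \ref{thm:limit} includes the statement that the laws \eqref{eq:fdd} are consistent. For example, if $\kappa_1<\kappa_2$, the random map $\cT_{\kappa_1}[B^1]$ preserves the law of $h_{\kappa_2}[B^2]$. This is a Burke property for Brownian queues with two reflecting ends. We expect $\cH$ to be invariant for the scaling limit of the multi-species dynamics, but we prove no dynamical limit here.
\end{remark}

\subsection{Outline of the rest of the paper}
Section \ref{sec:exact} proves Theorem \ref{thm:exact} and Corollary \ref{cor:tasep}. Section \ref{sec:layer} finds the scaling limit of one layer, and Section \ref{sec:limit} proves Theorem \ref{thm:limit}. The appendix contains a small example.

\section{Reflected queues and open ASEP}\label{sec:exact}

\subsection{Counting routings}
We need to allow orders other than \eqref{eq:order}. An \emph{arrangement} is any finite sequence of input sites and signed servers of the two rows. Rules (a)--(d) apply without change. In this section the ranks are independent with $\mathbb P(G\ge k)=q^k$, and $R$ is the number of routings.

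\begin{lemma}\label{lem:count}
Fix an arrangement and an input, and let $n_j$ be the number of input sites of class at least $j$. Condition on the set $\cZ$ of servers that output $0$. Let $p$ be the number of second-row servers outside $\cZ$, and assume $p>n_2$. Then $R\ge1$ almost surely, and
\[
\E[R\mid\cZ]=\prod_{j=2}^r\bigl(1-q^{p-n_j}\bigr)^{-1}.
\]
\end{lemma}

\begin{proof}
The set $\cZ$ determines the length $L$ of the positive second-row queue when it arrives at each server. Under the conditioning the ranks remain independent. The rank of a positive second-row server is conditioned on $G\ge L$ if the server is in $\cZ$, and on $G<L$ otherwise.

We use induction on $r$. For $r=1$, rule (d) is not circular and $R=1$.

Let $r\ge2$. A server facing $m$ customers of class $r$ selects one of them exactly when $G<m$. So these customers move independently of the others. For $\nu\ge0$, start $\nu$ of them at the right end, run the positive queues to the left end, and run the negative queues back. Call this \emph{run $\nu$}, and let $b(\nu)$ be the number of class-$r$ customers selected in the second row. The number that return is $\nu+n_r-b(\nu)$. Thus the run satisfies (d) if and only if $b(\nu)=n_r$. Also $b(0)\le n_r$.

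Call a server \emph{free} if it selects no class-$r$ customer in run $\nu$. Write $m$ for the number of such customers it faces in that run. Run $\nu+1$ differs from run $\nu$ by one extra customer. A server that meets this customer selects it exactly when $G=m$. In particular the queue contents increase with $\nu$. Hence all that runs $0,\dots,\nu$ reveal about the rank of a free server is $G\ge m$.

Given these runs, the extra customer is therefore selected by a free server with probability
\begin{itemize}
\item $1-q$, if the server is in the first row or is negative;
\item $(1-q)/(1-q^c)$, where $c=L-m$, if it is a positive second-row server outside $\cZ$;
\item $0$, if it belongs to $\cZ$.
\end{itemize}
Follow the positive queues from right to left. The number $c$ of customers of class less than $r$ in the second row starts at $0$. It increases by one at each free positive first-row server. It decreases by one at each free positive second-row server outside $\cZ$.

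We claim that the extra customer is in the first row with probability $\theta q^c$ and in the second row with probability $\theta(1-q^c)$. Here $\theta$ starts at $1$ and is multiplied by $q$ whenever $c$ decreases. The claim is preserved at the two kinds of servers because
\[
(1-q^c)+(1-q)q^c=1-q^{c+1},\qquad (1-q^c)\Bigl(1-\frac{1-q}{1-q^c}\Bigr)=q(1-q^{c-1}).
\]
On the way back the extra customer is in the second row, and each free negative second-row server contributes another factor $q$. Altogether
\[
\mathbb P\bigl(b(\nu+1)=b(\nu)\ \big|\ \text{runs }0,\dots,\nu\bigr)=q^{\,p-b(\nu)},
\]
and otherwise $b(\nu+1)=b(\nu)+1$. So $b$ visits $n_r$ almost surely, and the expected number of visits is $(1-q^{p-n_r})^{-1}$.

Now condition on runs $0,\dots,\nu$, with $b(\nu)=n_r$. Delete the class-$r$ customers and the servers that are not free, and subtract $m$ from the rank of each free server. The geometric law has no memory, so the result is a system of the same kind with $r-1$ classes. In it, $p$ and $n_j$ are replaced by $p-n_r$ and $n_j-n_r$. Its routings are the completions of run $\nu$. The induction hypothesis finishes the proof.
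\end{proof}

For an input in $\Omega_{\bl'}$ and $N=\ell_1$, we have $p-n_j=\ell_j-\ell_1$. By rule (d), the output has as many sites of each class $j\ge2$ as the input, so it lies in $\Omega_\bl$.

Fix an arrangement with $n$ second-row servers, and append $y$ positive first-row servers on the right. To the left of the appended servers, $L$ stays within a bounded distance of $y$. Each zero has probability $q^L$, and $v(y+1)=(A+o(1))v(y)$. Lemma \ref{lem:count} therefore gives
\begin{equation}\label{eq:finite}
\sum_{y\ge0}v(y)\,\E\bigl[C^Q R\,\one\{N=\ell_1\}\bigr]<\infty\qquad\text{if }ACq^{\ell_1}<1 .
\end{equation}
In particular the total weight in \eqref{eq:layer} is finite. It is positive, as one sees by taking $y=0$ and all $\xi_i$ negative. Lemma \ref{lem:count} also shows that $K_\bl$ is a Markov kernel.

\subsection{Queue operators}
The state of a queue is the vector $m=(m_j)$ of the numbers of customers of each class. Write $m_{>j}=\sum_{i>j}m_i$, define $m_{\ge j}$ likewise, and put $|m|=\sum_im_i$. On a positive queue define
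\[
J_i|m\rangle=|m+e_i\rangle,\qquad S_k|m\rangle=q^{m_{>k}}(1-q^{m_k})|m-e_k\rangle .
\]
The coefficient in $S_k$ is the probability that a server selects class $k$. An idle server corresponds to multiplication by $q^{|m|}$. On a negative queue, let $J_{-i}$ and $S_{-k}$ be the transposes of these operators. Thus every matrix is indexed by the states to its left and to its right. Put $J_0=1$.

Superscripts $(1),(2)$ indicate the row. We denote the idle operators by
\[
S^{(1)}_1,\ S^{(2)}_0\ \text{ (positive servers)},\qquad S^{(1)}_0,\ S^{(2)}_{-1}\ \text{ (negative servers)}.
\]
We call $S_k$ positive or negative according to the sign of its server. Operators on different queues commute.

Within one row, the definitions give the following relations for positive $S_k,S_l$ and $i>0$:
\begin{gather}
S_kS_l=qS_lS_k\quad(k>l),\qquad S_kJ_i=J_iS_k\quad(k>i),\qquad S_kJ_i=qJ_iS_k\quad(k<i),\label{eq:rel}\\
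S_iJ_i-qJ_iS_i=(1-q)q^{m_{>i}},\qquad S_iJ_i-J_iS_i=(1-q)q^{m_{\ge i}}.\notag
\end{gather}
The $J_i$ commute with each other, and those with $i\le0$ commute with every positive $S_k$. Going through the cases $i<k$, $i=k$, $i>k$, we obtain for positive $S_k,S_l$ and all $i$:
\begin{enumerate}[(i)]
\item $S_kJ_i-J_iS_k$ commutes with $S_l$ if $l<k$;
\item $S_kJ_i-qJ_iS_k$ commutes with $S_k$, and with $J_{i'}$ if $i'\le i$.
\end{enumerate}

Let $\rho_{kl}=1$ if $k>l$ and $\rho_{kl}=q$ otherwise. The generator $M$ of one bond acts on a family $F_{kl}$ from the two sides by
\[
(MF)_{kl}=\rho_{lk}F_{lk}-\rho_{kl}F_{kl},\qquad (FM)_{kl}=\rho_{kl}(F_{lk}-F_{kl}).
\]
Set $(\lambda_k,\bar\lambda_k)=(q,1)$ if $S_k$ is positive and $(\lambda_k,\bar\lambda_k)=(1,q)$ if it is negative.

\begin{lemma}\label{lem:bulk}
In each row, with $F_{kl}=S_kJ_iS_l$ and $F'_{ii'}=J_iS_kJ_{i'}$,
\begin{align}
(MF)_{kl}&=\lambda_kJ_iS_kS_l+\bar\lambda_lS_kS_lJ_i-(1+q)S_kJ_iS_l,\label{eq:b1}\\
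(F'M)_{ii'}&=\lambda_kJ_iJ_{i'}S_k+\bar\lambda_kS_kJ_iJ_{i'}-(1+q)J_iS_kJ_{i'}.\label{eq:b2}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that the servers are positive. For $k>l$, use $S_kS_l=qS_lS_k$. Then \eqref{eq:b1} at $(k,l)$ and at $(l,k)$ both follow from
\[
S_kJ_iS_l+S_lJ_iS_k=J_iS_kS_l+S_lS_kJ_i,
\]
which is (i). For $k=l$, equation \eqref{eq:b1} is the first part of (ii). For $i'\le i$, equation \eqref{eq:b2} at $(i,i')$ and at $(i',i)$ is the second part of (ii).

Negative servers are handled by transposition. It reverses products and the order of the indices, and exchanges $\lambda$ with $\bar\lambda$.

Finally let $S_k$ be positive and $S_l$ negative. They commute, and \eqref{eq:b1} at $(k,l)$ and at $(l,k)$ follows from $S_kJ_iS_l+S_lJ_iS_k=J_iS_kS_l+S_kS_lJ_i$. This holds because $J_i$ commutes with at least one of $S_k,S_l$.
\end{proof}

Input sites, second-row servers, and positive and negative first-row servers are represented respectively by
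\[
X_i=J^{(1)}_i,\qquad Y_k=S^{(2)}_k,\qquad U=\sum_{k\ge1}J^{(2)}_kS^{(1)}_k,\qquad \bar U=\sum_{k\le0}J^{(2)}_kS^{(1)}_k .
\]
Note that $X_i$ commutes with $Y_k$. Also $U$ acts only on the positive queues and $\bar U$ only on the negative ones. Since $U$ lengthens the positive second-row queue by one,
\begin{equation}\label{eq:Y0}
Y_0U=qUY_0 .
\end{equation}

\begin{lemma}\label{lem:serre}
For $k\ge1$ and $j\ge2$, the operators
\[
\tilde Y_k=\frac{Y_kU-qUY_k}{1-q},\qquad \tilde X_j=\frac{UX_j-qX_jU}{1-q}
\]
commute with $U$. Hence for a power series $\psi$, with $\partial\psi(z)=(\psi(z)-\psi(qz))/z$,
\begin{equation}\label{eq:push}
Y_k\psi(U)=\psi(qU)Y_k+\partial\psi(U)\tilde Y_k,\qquad \psi(U)X_j=X_j\psi(qU)+\tilde X_j\partial\psi(U).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{eq:b2} for the second row by $P_{ii'}=S_i^{(1)}S_{i'}^{(1)}$ and sum over $i,i'\ge1$. By \eqref{eq:rel} we have $MP=0$, so the left side vanishes. This gives $qU^2Y_k+Y_kU^2=(1+q)UY_kU$, which is the claim for $\tilde Y_k$.

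Next multiply \eqref{eq:b1} for the first row by $P_{kl}=J^{(2)}_kJ^{(2)}_l$ and sum over $k,l\ge1$. Now $PM=0$, which gives the claim for $\tilde X_j$. Formula \eqref{eq:push} follows for monomials by induction.
\end{proof}

\subsection{Boundary vectors}
Let $m^{(1)},m^{(2)}$ be the states of the positive queues and $\bar m^{(1)},\bar m^{(2)}$ those of the negative queues. Let $\mu$ be the restriction of $m^{(1)}+m^{(2)}$ to the classes $j\ge2$, and put $\bar\mu=\bar m^{(1)}+\bar m^{(2)}$. Define a row vector $\W$ and a column vector $\Vo$ by their entries
\[
W=C^{|m^{(2)}|}\,\one\{\bar m^{(1)}=0,\ \bar m^{(2)}=\mu\},\qquad V_0=\one\{m^{(2)}=0,\ m^{(1)}=\bar\mu\}.
\]
Put $\phi(z)=\sum_yv(y)z^y$ and $\V=\phi(U)\Vo$. Each entry of $\V$ is a finite sum. A first-row server does not change $\mu$ or $\bar\mu$, and so, for $j\ge2$,
\begin{equation}\label{eq:basic}
\W U=C\W,\quad \W\bar U=\W,\quad \W X_j=\W J^{(2)}_{-j},\quad \bar U\Vo=\Vo,\quad X_{-j}\Vo=X_j\Vo .
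\end{equation}

\begin{lemma}\label{lem:merge}
For $k\ge1$,
\[
\W\tilde Y_k=\W Y_{-k},\qquad (\bar UY_{-k}-qY_{-k}\bar U)\Vo=(1-q)S^{(1)}_k\Vo=(1-q)\tilde Y_k\Vo .
\]
\end{lemma}

\begin{proof}
Consider the two queues of one sign. Fix $j\ge2$, and suppose that the first and second rows hold $a$ and $b$ customers of class at least $j$. If a first-row server acts and then a second-row server, the output has class less than $j$ with probability $q^b(q^a+q(1-q^a))$. If they act in the opposite order, this probability is $q^b$. The first number minus $q$ times the second is
\[
(1-q)q^{a+b}.
\]
This is $1-q$ times the corresponding probability for one server facing the two queues merged. For the output $0$ the same combination vanishes, by \eqref{eq:Y0}.

Take differences in $j$. For each $k\ge1$, the combination acts on $\mu$ (or $\bar\mu$) as $1-q$ times the selection of class $k$ from the merged queue, where $k=1$ means an idle server. In the positive case it leaves $|m^{(2)}|$ unchanged. This proves the first two identities. For the last one, note that $Y_k\Vo=0$, and that a lone customer is selected with probability $1-q$.
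\end{proof}

Put $E=U+\bar U$, $E_L=qU+\bar U$ and $E_R=U+q\bar U$. The generators $M_L,M_R$ of the two boundaries act, for $k\ge1$ and $j\ge2$, by
\begin{gather*}
(M_LY)_{\pm k}=\pm\alpha Y_{-k},\qquad (XM_L)_{-j}=\alpha(X_j-X_{-j}),\\
(M_RY)_{\pm k}=\mp\beta Y_k,\qquad (XM_R)_j=\beta(X_{-j}-X_j).
\end{gather*}
All other components are zero.

\begin{lemma}\label{lem:boundary}
For all $i$ and $k$,
\begin{align}
\W E\,(M_LY)_k&=\W(\bar\lambda_kY_kE-E_LY_k), & \W E\,(XM_L)_i&=\W(X_iE_L-E_LX_i),\label{eq:L}\\
(M_RY)_k\,E\V&=(\lambda_kEY_k-Y_kE_R)\V, & (XM_R)_i\,E\V&=(E_RX_i-X_iE_R)\V .\label{eq:R}
\end{align}
\end{lemma}

\begin{proof}
The cases $k=0$ follow from \eqref{eq:Y0}, and the cases $i=0$ are trivial. Let $k\ge1$ and $j\ge2$.

\emph{Left boundary.} By \eqref{eq:basic}, $\alpha\W E=(1-q)\W$. After cancelling commuting terms, \eqref{eq:L} becomes
\begin{gather*}
(1-q)\W Y_{-k}=\W(Y_kU-qUY_k)=\W(\bar UY_{-k}-qY_{-k}\bar U),\\
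q\W(X_jU-UX_j)=0,\qquad (1-q)\W(X_j-X_{-j})=\W(X_{-j}\bar U-\bar UX_{-j}).
\end{gather*}
The first equality is Lemma \ref{lem:merge}. The second holds because $\bar U$ acts trivially when the negative first-row queue is empty. The third holds because $\W X_j=\W J^{(2)}_{-j}$, and $J^{(2)}_{-j}$ commutes with $U$. In the fourth, the server $\bar U$ faces a lone customer, so
\[
\W X_{-j}\bar U=\W\bigl(qX_{-j}+(1-q)J^{(2)}_{-j}\bigr)=\W\bigl(qX_{-j}+(1-q)X_j\bigr).
\]

\emph{Right boundary.} In the same way, \eqref{eq:R} becomes
\begin{gather}
\beta Y_kE\V=(1-q)\tilde Y_k\V=(\bar UY_{-k}-qY_{-k}\bar U)\V,\label{eq:R1}\\
\beta(X_{-j}-X_j)E\V=(UX_j-X_jU)\V,\qquad q(\bar UX_{-j}-X_{-j}\bar U)\V=0.\label{eq:R2}
\end{gather}
We have $E\V=\psi(U)\Vo$ with $\psi(z)=(1+z)\phi(z)$. The definition of $v$ gives $(1-q^y)(v(y)+v(y-1))=(1+A)v(y-1)$. Equivalently,
\[
\beta\,\partial\psi=(1-q)\phi .
\]
By \eqref{eq:push} and $Y_k\Vo=0$, we get $\beta Y_kE\V=(1-q)\phi(U)\tilde Y_k\Vo$. Both equalities in \eqref{eq:R1} now follow from Lemmas \ref{lem:serre} and \ref{lem:merge}.

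Next, $X_{-j}E\V=\psi(U)X_j\Vo$ by \eqref{eq:basic}. By \eqref{eq:push},
\[
\beta\bigl(\psi(U)X_j-X_j\psi(U)\bigr)=\beta(\tilde X_j-X_jU)\,\partial\psi(U)=(UX_j-X_jU)\,\phi(U).
\]
This is the first identity in \eqref{eq:R2}. Finally, $\bar UX_{-j}\V$ and $X_{-j}\bar U\V$ both equal $\phi(U)X_j\Vo$.
\end{proof}

\subsection{Proof of the exact formula}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
For $\sigma\in\Omega_{\bl'}$ and $\sigma'\in\Omega_\bl$, define
\begin{equation}\label{eq:T}
T(\sigma',\sigma)=\W E\,(Y_{\sigma'_1}X_{\sigma_1}E)\cdots(Y_{\sigma'_n}X_{\sigma_n}E)\V .
\end{equation}
The leftmost $E$ only contributes the factor $1+C$. A routing is a sequence of queue states. The probability that the ranks are compatible with it is the product of the corresponding matrix entries. Hence $T$ is a positive multiple of $K_\bl$, and it remains to prove $\cM T=T\cM$. Every term below is, up to bounded coefficients, part of a sum of the form \eqref{eq:finite}. So all rearrangements are justified.

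For a word $\tau=(\tau_0,\dots,\tau_n)$ in the alphabet $\{0,1,\pm2,\dots,\pm r\}$, put
\[
T_1(\tau,\sigma)=S^{(1)}_{\tau_0}J^{(1)}_{\sigma_1}S^{(1)}_{\tau_1}\cdots J^{(1)}_{\sigma_n}S^{(1)}_{\tau_n},\qquad
T_2(\sigma',\tau)=J^{(2)}_{\tau_0}S^{(2)}_{\sigma'_1}J^{(2)}_{\tau_1}\cdots S^{(2)}_{\sigma'_n}J^{(2)}_{\tau_n}.
\]
Then $T=\W T_2T_1\V$, where the product includes the sum over $\tau$. Define a \emph{move} on two adjacent factors by
\[
S_kJ_i\mapsto\lambda_kJ_iS_k-\tfrac{1+q}2S_kJ_i,\qquad J_iS_k\mapsto\bar\lambda_kS_kJ_i-\tfrac{1+q}2J_iS_k .
\]
By Lemma \ref{lem:bulk}, the action of $M$ on two consecutive indices of one word is the sum of the moves on the two pairs between them.

Let $\cM_0$ be the sum of the bond generators, for words of any length. In $T_1$ or $T_2$, the action of $\cM_0$ on $\tau$ is the sum of the moves on all $2n$ adjacent pairs. Its action on $\sigma$ or $\sigma'$ is the same sum without the first and last pairs. Write $e(\cdot)$ for the sum of these two end moves. Then
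\[
\cM_0T_1=T_1\cM_0+e(T_1),\qquad \cM_0T_2=T_2\cM_0-e(T_2),
\]
and therefore
\[
\cM_0T-T\cM_0=\W\,T_2\,e(T_1)-e(T_2)\,T_1\V .
\]
The terms with coefficient $(1+q)/2$ cancel. Two expressions remain. One is \eqref{eq:T} with its left block $EY_kX_i$ replaced by
\[
X_iE_LY_k-\bar\lambda_kY_kEX_i .
\]
The other is \eqref{eq:T} with its right block $Y_kX_iE$ replaced by
\[
Y_kE_RX_i-\lambda_kX_iEY_k .
\]

On the other hand, \eqref{eq:L} and $X_iY_k=Y_kX_i$ show that $M_LT-TM_L$ is obtained by replacing the left block with
\[
(\bar\lambda_kY_kE-E_LY_k)X_i-(X_iE_L-E_LX_i)Y_k=\bar\lambda_kY_kEX_i-X_iE_LY_k .
\]
Similarly, by \eqref{eq:R}, $M_RT-TM_R$ is obtained by replacing the right block with $\lambda_kX_iEY_k-Y_kE_RX_i$. These cancel the two bulk expressions, so $\cM T=T\cM$.

Thus $K_\bl\pi_{\bl'}$ is a stationary probability measure on $\Omega_\bl$, and it equals $\pi_\bl$. Since $ACq^{\ell_j}<1$ for all $j$, we can iterate.
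\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tasep}]
For $q=0$, Lemma \ref{lem:count} gives $R=1$, and $v(y)=A^y$. Raising $y$ by one lowers $N$ by one as long as $N\ge1$. So for $\ell_j\ge1$ at most one value of $y$ is allowed, and Theorem \ref{thm:exact} applies directly.

It remains to consider a layer with $N=0$. We claim that raising $y$ by one does not change the output. Fix $j\ge2$ and call the customers of class at least $j$ \emph{old}. Compare the two layers, starting each with the same number $\nu$ of old customers at the right end. If $\nu\le y$, the additional server does not affect the old customers.

If $\nu>y$, it moves one old customer from the first row to the second. While this discrepancy lasts, the positive first-row queue of the original layer contains an old customer. Its second-row queue therefore contains only old customers. Since $N=0$, every positive second-row server selects an old customer, in both layers. The discrepancy disappears either at a first-row server or at the left end, where the queues are merged. So the same $\nu$ satisfies (d) in both layers, and the outputs agree. This proves the claim.

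Raising $y$ multiplies the weight by $AC$. For $AC<1$ we may therefore restrict $y$ to its smallest value without changing $K_\bl$. After clearing denominators, the intertwining relation for the restricted kernel is a polynomial identity in $(A,C)$. So it holds for all $A,C\ge0$.
\end{proof}

\section{Scaling limit of one layer}\label{sec:layer}
In this section functions are indexed by $k=0,\dots,n$ and interpolated linearly. For $k\ge1$, position $k$ lies just to the right of $\xi_k$, and position $0$ is the left end. Put
\[
B_1(k)=\sum_{i\le k}\xi_i,\qquad B_2(k)=\sum_{i\le k}\zeta_i,\qquad D=\frac{B_1-B_2}2,\qquad D^*=\max D .
\]
Let $G^*$ be the largest rank in the layer.

\subsection{A reflection estimate}
We use an approximate form of Skorokhod's formula.

\begin{lemma}\label{lem:sk}
Let $u,f,b$ be sequences such that $u\ge f$ and $u-b$ is nondecreasing. Suppose that $u(k)-f(k)\le\Gamma$ whenever $(u-b)(k)>(u-b)(k-1)$, where $\Gamma\ge0$. Then
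\[
0\le(u-b)(k)-\max\Bigl\{(u-b)(0),\ \max_{l\le k}(f-b)(l)\Bigr\}\le\Gamma .
\]
\end{lemma}

\begin{proof}
The lower bound follows from monotonicity. For the upper bound, consider the last increase of $u-b$ at or before $k$.
\end{proof}

Let $I(k)$ be the number of zeros output to the right of position $k$. The positive second-row queue has length $y+D(n)-D(k)+I(k)$ at position $k$. Just after a zero is output, this length is at most the largest second-row rank $G^\circ$. Reading Lemma \ref{lem:sk} from right to left gives
\begin{equation}\label{eq:idle}
0\le I(k)-\Bigl(\max_{l\ge k}D(l)-D(n)-y\Bigr)_+\le G^\circ,\qquad Q=y+D(n)+N .
\end{equation}
In particular,
\begin{equation}\label{eq:y}
|y-(D^*-D(n)-\ell)|\le G^\circ\qquad\text{if }N=\ell>G^\circ .
\end{equation}

\subsection{The law of a layer}

\begin{proposition}\label{prop:law}
Let Assumption \ref{ass} hold, and let $\ell/\sqrt n\to\kappa>0$. Under $\Q_\ell$, the pair $n^{-1/2}(B_1(n\,\cdot),B_2(n\,\cdot))$ converges in law to $\mathbb P_\kappa$, and $G^*/\sqrt n\to0$ in probability.
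\end{proposition}

\begin{proof}
Since $\ell\to\infty$, we have $A_nC_nq^\ell<1$ for large $n$. Take as reference measure independent uniform signs and independent geometric second-row ranks. Regard $N=N(y)$ as a function of $y$.

Raising $y$ by one adds one customer to the positive second-row queue. Each idle server selects this customer with probability $1-q$. As in Lemma \ref{lem:count}, given the signs and the queue trajectories for the values $0,\dots,y$, we have $N(y+1)=N(y)$ with probability $q^{N(y)}$. Otherwise $N(y+1)=N(y)-1$.

Thus $N$ takes the value $\ell$ if and only if $N(0)\ge\ell$. In that case let $y^*$ be the first $y$ with $N(y)=\ell$. The event $N(y^*+i)=\ell$ has conditional probability $q^{\ell i}$. The weight $C^Qv(y)$ at $y^*+i$ is at most $(C(A+1)/(1-q))^i$ times the weight at $y^*$. So the layers with $y>y^*$ have total probability $o(1)$.

Up to $o(1)$ in total variation, we may therefore take $y=y^*$ and use the unnormalized density
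\[
F_n=C^{\,y^*+D(n)+\ell}\,v(y^*)\,\one\{N(0)\ge\ell\}.
\]
The ratio $v(y)/A^y=\prod_{i\le y}(1+q^i/A)/(1-q^i)$ is bounded. It tends to a positive constant as $y\to\infty$ and $A\to1$.

Under the reference measure $G^\circ/\sqrt n\to0$. Apply Donsker's theorem, \eqref{eq:idle} and \eqref{eq:y}. The rescaled walks and $F_n$ converge jointly in law to two Brownian motions and a positive constant times
\[
e^{-\ssc D^*-\sa(D^*-D(1)-\kappa)}\,\one\{D^*-D(1)>\kappa\}.
\]
Here we used that $D^*-D(1)$ has no atom. The last expression is proportional to \eqref{eq:Pk}.

By \eqref{eq:idle}, $y^*\le2\max|D|+G^\circ$ on the event $N(0)\ge\ell$. So for some constant $c$,
\[
F_n\le c\exp\bigl(c(\max|D|+G^\circ)/\sqrt n\bigr).
\]
The right side is bounded in $L^2$. Hence $(F_n)$ is uniformly integrable, and the convergence of the walks follows. Under $\Q_\ell$ we also get $G^\circ=o(\sqrt n)$ and $y=O(\sqrt n)$ in probability. Given $y$, the $n+y$ first-row ranks are independent geometric variables. Therefore $G^*=o(\sqrt n)$ in probability.
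\end{proof}

\subsection{The output of a layer}
The \emph{level-$j$ heights} of a configuration $\sigma$ are
\[
f^+(k)=\sum_{i\le k}\bigl(2\cdot\one\{\sigma_i\ge j\}-1\bigr),\qquad f^-(k)=\sum_{i\le k}\bigl(2\cdot\one\{\sigma_i>-j\}-1\bigr).
\]
Their difference at $k=n$ is $\Delta=2\ell_j$. We use \eqref{eq:hpm} and \eqref{eq:cT} on $[0,n]$ in place of $[0,1]$. The symbol $\approx$ means equality up to an absolute constant times $G^*+1$, uniformly in the position.

\begin{proposition}\label{prop:output}
There is an absolute constant $c>0$ with the following property. Consider a layer with $N=\ell_1$ and
\[
G^*+1\le c\min\{\ell_1,\ \ell_2-\ell_1\},
\]
where $\ell_2=n$ if $r=1$. For every input in $\Omega_{\bl'}$ and every routing, the level-$1$ heights of the output are $\approx h_{\ell_1}[B]$. For $j\ge2$, its level-$j$ heights are $\approx\cT_{\ell_1}[B](f)$, where $f$ is the pair of level-$j$ heights of the input.
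\end{proposition}

\begin{proof}
Write $h_{\ell_1}[B]=(h^+,h^-)$. The level-$1$ heights of the output are $B_2-2(\ell_1-I)$ and $B_2$. So the first claim follows from \eqref{eq:idle} and \eqref{eq:y}. These also give
\begin{equation}\label{eq:hplus}
h^+(k)-h^+(n)\approx B_2(k)-B_2(n)+2\Bigl(\max_{l\ge k}D(l)-D(n)-y\Bigr)_+,\qquad h^-(n)-h^+(n)\approx2\ell_1 .
\end{equation}

Fix $j\ge2$ and count only customers of class at least $j$. Define $u^\pm$ and $g^\pm$ by requiring that $u^\pm-f^\pm$ and $g^\pm-u^\pm$ be twice the lengths of the first-row and second-row queues of sign $\pm$. By conservation of customers, the level-$j$ heights of the output are $g^\pm-g^\pm(0)$.

The function $u^--B_1$ increases exactly when a negative first-row server selects none of these customers. The queue then holds at most $G^*$ of them. The same holds for $g^--B_2$ in the second row, and for the positive queues read from right to left. Lemma \ref{lem:sk} gives
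\begin{align*}
(u^--B_1)(k)&\approx\max\Bigl\{u^-(0),\ \max_{l\le k}(f^--B_1)(l)\Bigr\},\\
(g^--B_2)(k)&\approx\max\Bigl\{g^-(0),\ \max_{l\le k}(u^--B_2)(l)\Bigr\},\\
(u^+-B_1)(k)&\approx\max\Bigl\{(u^+-B_1)(n),\ \max_{l\ge k}(f^+-B_1)(l)\Bigr\},\\
(g^+-B_2)(k)&\approx\max\Bigl\{(g^+-B_2)(n),\ \max_{l\ge k}(u^+-B_2)(l)\Bigr\}.
\end{align*}
Rule (d) says that
\[
u^-(0)=0,\qquad g^-(0)=g^+(0)=:t',\qquad g^-(n)-\Delta=g^+(n)=:s' .
\]
The $y$ additional servers transfer these customers until at most $G^*$ remain or the servers run out. Hence $u^+(n)\approx\max\{f^+(n),\,s'-2y\}$.

Substitute the formulas for $u^\pm$ into those for $g^\pm$ and use \eqref{eq:hplus}. The result is
\begin{equation}\label{eq:g}
g^+\approx\max\{\Phi^+,\ s'+h^+-h^+(n)\},\qquad g^-\approx\max\{\Phi^-,\ t'+h^-\}.
\end{equation}
Evaluating at the endpoints gives
\[
t'\approx\max\{\Phi^+(0),\ s'-h^+(n)\},\qquad s'\approx\max\{\Phi^-(n),\ t'+h^-(n)\}-\Delta .
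\]
Eliminating $s'$, we obtain
\[
t'\approx\max\{t,\ t'-2(\ell_j-\ell_1)\},
\]
where $t$ is as in Section \ref{sec:main}. If $c$ is small, the error is less than $2(\ell_j-\ell_1)$, so the maximum must be attained by $t$. Thus $t'\approx t$ and $s'\approx s$. Now \eqref{eq:g} proves the claim.
\end{proof}

\section{Proof of the limit theorem}\label{sec:limit}
The proof of Theorem \ref{thm:limit} has three steps.

\medskip\noindent\emph{Step 1: finitely many nonzero levels.}
Fix $0<\kappa_1<\dots<\kappa_r$, and put $\ell_j=\lfloor\kappa_j\sqrt n\rfloor$ and $\ell_{r+1}=n$. Map the classes at most $\ell_1$ to $0$, and the classes in $(\ell_j,\ell_{j+1}]$ to $j$. The resulting configuration has law $\pi_\bl$. Its level-$j$ heights differ from $(h_n(\kappa_j,\cdot),h_n(-\kappa_j,\cdot))$ by at most a constant. For large $n$, Theorem \ref{thm:exact} applies, whatever the sign of $\sa+\ssc$.

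By \eqref{eq:K}, one application of $K_\bl$ can be carried out as follows. Choose a layer with density $\Pi R$ with respect to $\Q_{\ell_1}$, where $\Pi=\prod_{j\ge2}(1-q^{\ell_j-\ell_1})$. Then choose one of its routings uniformly. Since $R\ge1$, the law of this layer is within $1-\Pi$ of $\Q_{\ell_1}$ in total variation, for every input. Here $\Pi\to1$.

The same holds for each of the $r$ kernels. So, outside an event of probability $o(1)$, a sample from $\pi_\bl$ is obtained by routing the zero word through independent layers with laws $\Q_{\ell_r},\dots,\Q_{\ell_1}$.

By Proposition \ref{prop:law}, the rescaled walks of these layers converge to $B^r,\dots,B^1$, and all ranks are $o(\sqrt n)$. Proposition \ref{prop:output} therefore applies to each layer with probability tending to one. The maps $h_\kappa[B]$ and $\cT_\kappa[B](f)$ commute with rescaling. They are jointly Lipschitz in $(\kappa,B,f)$ for the uniform norm. The continuous mapping theorem gives joint convergence of the sections $n^{-1/2}h_n(\pm\kappa_j,\cdot)$ to the right side of \eqref{eq:fdd}.

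\medskip\noindent\emph{Step 2: tightness.}
Each integer occurs at most once among the $\sigma_i$. Hence, for $\kappa<\kappa'$,
\begin{equation}\label{eq:lip}
0\le h_n(\kappa,x)-h_n(\kappa',x)\le2(\kappa'-\kappa)\sqrt n+2 .
\end{equation}
On a compact set, the modulus of continuity of $n^{-1/2}h_n$ is thus controlled by the moduli of the sections along a finite grid of nonzero $\kappa$, together with the mesh of the grid. By Step 1, the fields are tight and every limit is continuous. Step 1 also identifies the finite-dimensional distributions of the limit on a dense set. This proves the convergence.

\medskip\noindent\emph{Step 3: the section at zero.}
By \eqref{eq:lip}, $\cH(-\kappa,\cdot)\to\cH(0,\cdot)$ uniformly as $\kappa\downarrow0$. The section $\cH(-\kappa,\cdot)$ has the law of $B_2$ under $\mathbb P_\kappa$. By dominated convergence in \eqref{eq:Pk}, $\mathbb P_\kappa\to\mathbb P_0$ in total variation. So $\cH(0,\cdot)$ has the law of $B_2$ under $\mathbb P_0$. \qed

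\appendix
\section{An example with two sites}
Let $n=2$, $A=C=0$ and $\bl=(0,1)$. The measure $\pi_{\bl'}$ is uniform on the four words $(\pm2,0)$ and $(0,\pm2)$. Solving the balance equations directly gives
\[
\pi_\bl(-2,-1):\pi_\bl(-1,-2):\pi_\bl(1,-2):\pi_\bl(-2,1)=(3-q):(1+q):(4-2q):2 .
\]
We recover the first ratio from Theorem \ref{thm:exact}.

Both outputs are negative, so $\zeta_1=\zeta_2=-$. Since $C=0$, we need $Q=0$, which forces $y=0$ and $\xi_1=\xi_2=-$. Let $\nu$ be the number of class-$2$ customers leaving the left end. The outputs $(-2,-1)$ and $(-1,-2)$ have weights
\[
\sum_{\nu\ge1}(1-q^\nu)q^{\nu-1}=\frac1{1-q^2},\qquad \sum_{\nu\ge1}q^\nu(1-q^\nu)=\frac q{1-q^2},
\]
with one exception. If the input is $(-2,0)$, then with probability $1-q$ the server $\xi_1$ passes the customer to the second row in front of $\zeta_2$. In that case the two weights are interchanged. Summing over the four inputs and multiplying by $1-q^2$ gives
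\[
(3+q)+q(1-q)=(3-q)(1+q),\qquad q(3+q)+(1-q)=(1+q)^2 .
\]
The ratio is $(3-q):(1+q)$, as required.

\end{document}
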